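\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\A{\mathcal{A}}
\def\g{\mathfrak{g}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bif}{Bif}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Higher bifurcation currents for representations in simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A holomorphic family of random products in a complex simple group has one bifurcation current for each simple root. For Zariski dense families we show that, in degrees up to the number of moduli, the support of an exterior product of these currents depends only on the set of roots which occur in it. This proves, for all simple groups and for semigroups, the statement conjectured by Deroin and Dujardin for subgroups of $PSL_2(\C)$.
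\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The bifurcation current of a holomorphic family of rational maps was introduced by DeMarco in \cite{DM}. It is the $dd^c$ of the Lyapunov exponent, and its support is the bifurcation locus. Bassanelli and Berteloot \cite{BB} began the study of its exterior powers. These detect parameters at which several independent bifurcations happen at once, see \cite{Du}. Their supports usually shrink as the power grows. For example, on the moduli space of cubic polynomials the square of the current has compact support, and the current itself does not.

Deroin and Dujardin \cite{DD1} defined a bifurcation current $T$ for holomorphic families of representations of a finitely generated group in $PSL_2(\C)$, using the Lyapunov exponent of a random walk. They proved that its support is the bifurcation locus in the sense of Sullivan. They conjectured that in this setting the supports do not shrink, so that every power of $T$ allowed by the dimension is supported on the whole bifurcation locus, see Section 5 of \cite{DD1}. In Theorem D of \cite{DD2} they showed, for the space of projective structures on a compact Riemann surface, that the support of the top power contains the boundary of the Bers slice. Martin-Baillon \cite{MB} extended the current of bidegree $(1,1)$ and the description of its support to representations in $SL_d(\C)$. We treat all exterior products of bifurcation currents, for every simple group.

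Let $G$ be a connected, simply-connected, simple complex algebraic group with Lie algebra $\g$, simple roots $\alpha_i$ and fundamental representations $V_i$. Let $\A$ be a finite or countable alphabet, let $\Gamma$ be the semigroup of nonempty words in $\A$, and let $\mu$ be a probability measure which charges every letter. A \emph{family} over a connected complex manifold $\Lambda$ is a collection of homomorphisms $\rho_\lambda: \Gamma \to G$ which depend holomorphically on $\lambda \in \Lambda$. As in \cite{DD1} we assume an exponential moment: every point of $\Lambda$ has a neighborhood $U$ such that, for some $\kappa > 0$,
\begin{equation}\label{moment}
\sum_{a \in \A} \mu(a) \sup_{\lambda \in U} \|\rho_\lambda(a)\|^{\kappa} < \infty.
\end{equation}
The norm may be taken in any faithful representation. We write $\mu^n$ for the product measure on words of length $n$. The top Lyapunov exponent in a representation $V$ is
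\begin{equation}\label{exponent}
\chi_V(\lambda) = \lim_{n \to \infty} \frac{1}{n} \sum_w \mu^n(w) \log \|\rho_\lambda(w)\|_V.
\end{equation}
It is a locally bounded plurisubharmonic function. The \emph{bifurcation currents} of the family are $T_i = dd^c \chi_{V_i}$. For a nonempty set $I$ of indices we put
\[
\Bif_I = \supp \bigwedge_{i \in I} T_i .
\]

A tangent vector $X$ at $\lambda$ is \emph{trivial} if the derivative of $\rho$ along $X$ is an infinitesimal conjugation. The \emph{number of moduli} $r$ of the family is the largest codimension of the space of trivial vectors at a parameter where $\rho_\lambda(\Gamma)$ is Zariski dense. For a finite alphabet this is the generic rank of the map from $\Lambda$ to the character variety.

\begin{theorem}\label{main}
Suppose that $\rho_\lambda(\Gamma)$ is Zariski dense in $G$ for at least one $\lambda$. Choose an integer $k_i \geq 1$ for each $i \in I$, and let $k = \sum k_i$.
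\begin{enumerate}
\item If $k > r$, then $\bigwedge_{i \in I} T_i^{k_i} = 0$.
\item If $k \leq r$, then the support of $\bigwedge_{i \in I} T_i^{k_i}$ is $\Bif_I$.
\end{enumerate}
\end{theorem}

The image $\rho_\lambda(\Gamma)$ need not be closed under inversion, and no faithfulness is assumed. The theorem has the following consequence for a single Lyapunov exponent.

\begin{corollary}\label{powers}
Under the hypothesis of Theorem \ref{main}, for every irreducible representation $V$ of $G$ and every $1 \leq k \leq r$,
\[
\supp \, (dd^c \chi_V)^k = \supp \, dd^c \chi_V .
\]
\end{corollary}

Our second main theorem describes these supports without reference to $\mu$. A matrix is \emph{proximal} if it has a single eigenvalue of largest modulus, counted with algebraic multiplicity. An element of $G$ is \emph{loxodromic} if it is proximal in every $V_i$. We call a family \emph{admissible} if every $\rho_\lambda(\Gamma)$ is Zariski dense and contains a loxodromic element.

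\begin{definition}
Let $b$ be a word which is proximal in $V_i$ on an open subset of $\Lambda$, with rank one spectral projector $\Pi_\lambda$. For $y \in \Gamma$, the holomorphic function $t_y(\lambda) = \tr(\Pi_\lambda \rho_\lambda(y))$ is called an $i$-tangency function.

A point $\lambda$ is a tangency of type $(i_1, \ldots, i_k)$ if there is a flag $\Lambda = Z_0 \supset Z_1 \supset \ldots \supset Z_k$ of germs of complex submanifolds at $\lambda$ such that, for $1 \leq j \leq k$:
\begin{enumerate}
\item $Z_j$ has codimension one in $Z_{j-1}$;
\item some $i_j$-tangency function vanishes on $Z_j$, but not identically on $Z_{j-1}$.
\end{enumerate}
\end{definition}

The function $t_y$ vanishes exactly when $y$ carries the attracting line of $b$ into the repelling hyperplane of $b$.

\begin{theorem}\label{tangency}
For an admissible family, the support of $T_{i_1} \wedge \ldots \wedge T_{i_k}$ is the closure of the set of tangencies of type $(i_1, \ldots, i_k)$. In particular it does not depend on $\mu$.
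\end{theorem}

Both theorems rest on a comparison of the Lyapunov exponent with the spectral radii of single words. This comparison holds after intersecting with an arbitrary closed positive current, and it does not involve the group $G$. For a family of homomorphisms $\rho_\lambda: \Gamma \to SL(V)$, let $\ell_g(\lambda)$ be the logarithm of the spectral radius of $\rho_\lambda(g)$.

\begin{theorem}\label{words}
Let $\rho_\lambda: \Gamma \to SL(V)$ be a holomorphic family satisfying \eqref{moment}. Suppose that every $\rho_\lambda(\Gamma)$ is strongly irreducible and contains a proximal element. Let $S$ be a closed positive current on an open set $U \subset \Lambda$. The following are equivalent:
\begin{enumerate}
\item $dd^c \chi_V \wedge S = 0$ on $U$;
\item $dd^c \ell_g \wedge S = 0$ on $U$ for every $g \in \Gamma$.
\end{enumerate}
\end{theorem}

\subsection{Methods}

The proof has two steps, given in Sections \ref{step1} and \ref{step2}.

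In Section \ref{step1} we remove a small amount of mass from one word. The Lyapunov exponent of the modified walk is still plurisubharmonic. If $dd^c \chi_V \wedge S$ vanishes, the contribution of that word must therefore be superharmonic along $S$. For a high power $g^n$ the contribution is close to $n \ell_g$, which is plurisubharmonic, and Theorem \ref{words} follows. The regularity of a Lyapunov exponent as a function of the probabilities is due to Peres \cite{P}. We compute the variation by centering the norm cocycle, the device used for the central limit theorem in \cite{BQ}.

In Section \ref{step2} we show that a single tangency is a limit of transverse double tangencies of the same type. We find a word $g$ which crosses exactly one wall of the Weyl chamber. In $V_i$ the powers of $g$ then have two leading terms, coming from the two highest weights. The zeros of the resulting tangency functions accumulate on the wall, as in the theorem of Beraha, Kahane and Weiss \cite{BKW}, and we choose two exponents for which two such zero sets cross. Raising the order of a bifurcation one hypersurface at a time is the strategy which Astorg and Bianchi \cite{AB} used to prove the analogue of Corollary \ref{powers} for polynomial skew products. Theorem \ref{tangency} is modelled on Dujardin's description of the supports for rational maps \cite{Du}.

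\subsection{Remarks}

When $S$ is the constant function $1$ and the image is a group, Theorem \ref{words} is essentially the support theorem of \cite{DD1} and \cite{MB}. The approximation of the current by random hypersurfaces in Proposition \ref{slice} also follows \cite{DD1}.

We do not use Sullivan's theorem relating stability and discreteness. It is not available for semigroups or in higher rank, where the sets $\Bif_{\{i\}}$ can differ from one another, see Section \ref{examples}.

Since $\Gamma$ is free, a family with values in a quotient of $G$ by a central subgroup lifts to $G$ locally on $\Lambda$, one letter at a time. The exponents do not depend on the lift, so the results apply to these groups as well.

\section{Background on simple groups}\label{groups}

We fix a maximal torus of $G$ and regard roots and weights as characters of it. Let $\omega_i$ be the highest weight of $V_i$. The weights $\omega_i$ and $\omega_i - \alpha_i$ have multiplicity one, and $\omega_i - 2\alpha_i$ is not a weight. Every other weight of $V_i$ has the form
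\begin{equation}\label{weights}
\omega_i - \sum_j n_j \alpha_j, \qquad n_j \geq 0, \quad n_i \geq 1, \quad n_j \geq 1 \text{ for some } j \neq i.
\end{equation}
We use Hermitian norms which are invariant under a maximal compact subgroup. If $V$ is irreducible with highest weight $\sum m_i \omega_i$, the Cartan decomposition gives $\|g\|_V = \prod \|g\|_{V_i}^{m_i}$. It follows that
\begin{equation}\label{linear}
\chi_V = \sum m_i \chi_{V_i}.
\end{equation}

The Zariski closure of a subsemigroup of an algebraic group is a subgroup. As $G$ is connected, a Zariski dense subsemigroup is strongly irreducible on each $V_i$, meaning that it preserves no finite union of proper nonzero subspaces. We use two further facts.

\begin{enumerate}
\item[(Z1)] A Zariski dense subgroup of $G$ contains two elements which generate a Zariski dense subgroup \cite{T}. The pairs with this property form a Zariski open subset of $G^2$, see Theorem 4.1 of \cite{BGGT}.
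\item[(Z2)] A subsemigroup which is Zariski dense in $G$, regarded as a real algebraic group, contains a loxodromic element, see Chapter 6 of \cite{BQ}.
\end{enumerate}

\begin{lemma}\label{real}
Let $H$ be a Zariski dense subsemigroup of $G$. If $\tr \Ad(h)$ is not real for some $h \in H$, then $H$ contains a loxodromic element.
\end{lemma}

\begin{proof}
Let $\mathfrak{h}$ be the Lie algebra of the real Zariski closure of $H$. It is nonzero, since $H$ is infinite. The complex subspaces $\mathfrak{h} \cap \sqrt{-1}\,\mathfrak{h}$ and $\mathfrak{h} + \sqrt{-1}\,\mathfrak{h}$ are stable under $H$, so they are ideals. Hence $\mathfrak{h}$ is either $\g$ or a real form of $\g$. In the second case every $\Ad(h)$ preserves a real form and has real trace. So $\mathfrak{h} = \g$, and (Z2) applies.
\end{proof}

We call a family \emph{effective} if no nonzero tangent vector is trivial. Effectiveness and admissibility both pass to submanifolds of $\Lambda$. Let $(\mathcal{O}, \m)$ be the local ring of $\Lambda$ at a point $\lambda_0$. The $q$-jets at $\lambda_0$ of holomorphic maps to $G$ form the connected algebraic group $J_q = G(\mathcal{O}/\m^{q+1})$.

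\begin{lemma}\label{jets}
If the family is effective and $\rho_{\lambda_0}(\Gamma)$ is Zariski dense, then the $q$-jets of the maps $\lambda \mapsto \rho_\lambda(w)$, $w \in \Gamma$, are Zariski dense in $J_q$ for every $q$.
\end{lemma}

\begin{proof}
The closure $H_q$ of these jets is a subgroup which maps onto $G$. The intersection of $H_1$ with the kernel $\g \otimes \m/\m^2$ of $J_1 \to G$ is a $G$-submodule. As $\g$ is simple, it equals $\g \otimes E$ for a subspace $E \subset \m/\m^2$. Suppose that a nonzero tangent vector $X$ annihilates $E$. Differentiation along $X$ maps $H_1$ to a subgroup of $G \ltimes \g$ which projects isomorphically onto $G$. This is a Levi subgroup, so it is conjugate to $G$ by an element of $\g$. This says that $X$ is trivial, contrary to the hypothesis. Therefore $H_1 = J_1$.

For $q > 1$, the Lie algebra of $H_q$ meets $\g \otimes \m/\m^{q+1}$ in a subalgebra which maps onto $\g \otimes \m/\m^2$. Since $[\g, \g] = \g$, this subalgebra is all of $\g \otimes \m/\m^{q+1}$.
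\end{proof}

\section{Background on currents and random products}\label{background}

We refer to \cite{BT} and to Chapter III of \cite{De} for the facts on currents. We normalize $dd^c$ so that $dd^c \log|t|$ is the divisor $[t = 0]$. If $u$ is locally bounded and plurisubharmonic (psh) and $R$ is a closed positive current, then $dd^c u \wedge R = dd^c(uR)$ is a closed positive current with support in $\supp R$. Let $S = dd^c u_1 \wedge \ldots \wedge dd^c u_m$, where the $u_j$ are locally bounded and psh.

\begin{enumerate}
\item[(C1)] The current $S$ does not depend on the order of the factors. It has no mass on a nowhere dense analytic subset.
\item[(C2)] If the $u_j$ are continuous, then $R \mapsto S \wedge R$ is continuous for weak convergence of closed positive currents. For a hypersurface $Z$, the current $S \wedge [Z]$ is the extension by zero of the product $S|_{Z_{reg}}$ formed on the regular part of $Z$.
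\item[(C3)] A closed positive current of bidimension $(p,p)$ vanishes if it is supported on a real submanifold whose complex tangent spaces have dimension less than $p$.
\item[(C4)] If a sequence of psh functions is locally uniformly bounded above, and converges almost everywhere to a psh function $u \not\equiv -\infty$, then it converges to $u$ in $L^1_{loc}$.
\end{enumerate}

\noindent
The absence of mass on the singular part of $Z$ in (C2) is (C1) on a resolution of $Z$. The functions $\ell_g$ are continuous and psh. The limit in \eqref{exponent} is non-negative, and it is decreasing along the powers of $2$. This is why $\chi_V$ is locally bounded and psh.

For $g \in SL(V)$ and points $x, x' \in \PP(V)$, represented by unit vectors, put
\[
\sigma(g,x) = \log\|gx\|, \qquad d(x,x') = \|x \wedge x'\|, \qquad N(g) = \max(\|g\|, \|g^{-1}\|).
\]
For $0 < s \leq 1$ we have the elementary estimates
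\begin{equation}\label{lipschitz}
d(gx, gx') \leq N(g)^4 d(x,x'), \qquad |\sigma(g,x) - \sigma(g,x')| \leq \frac{2}{s} N(g)^{2s} d(x,x')^s.
\end{equation}

Let $\eta$ be a probability measure on $SL(V)$ with an exponential moment and top exponent $\chi$. Suppose that its support generates a strongly irreducible semigroup with a proximal element. The following results are due to Furstenberg, Guivarc'h, Raugi and Le Page. See \cite{BL}, and Chapters 4, 13 and 14 of \cite{BQ}.

\begin{enumerate}
\item[(R1)] There is a unique $\eta$-stationary probability measure $\nu$ on $\PP(V)$. It has no mass on proper projective subspaces, and $\chi = \iint \sigma \, d\eta \, d\nu$.
\item[(R2)] For every small $s > 0$ there is an $n_0$ such that
\[
\sup_{x \neq x'} \int \left( \frac{d(gx, gx')}{d(x,x')} \right)^{s} d\eta^{*n_0}(g) < 1.
\]
\item[(R3)] Let $y_n = g_n \cdots g_1$, where the $g_j$ are independent with law $\eta$. Fix nonzero $v \in V$ and $f \in V^*$. Almost surely, $\frac{1}{n} \log|f(y_n v)|$ tends to $\chi$, and so does $\frac{1}{n}$ times the logarithm of the spectral radius of $y_n$.
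\end{enumerate}

\section{Currents of single words}\label{step1}

In this section the family satisfies the hypotheses of Theorem \ref{words}. We write $\chi = \chi_V$, and we often write $g$ for $\rho_\lambda(g)$.

\subsection{Varying the probability measure}

\begin{lemma}\label{center}
There are continuous functions $\psi_\lambda$ on $\PP(V)$, bounded locally uniformly in $\lambda$, such that the cocycle $\tilde\sigma_\lambda(w,x) = \sigma(w,x) + \psi_\lambda(wx) - \psi_\lambda(x)$ satisfies
\begin{equation}\label{centered}
\sum_w \mu^n(w) \, \tilde\sigma_\lambda(w,x) = n \chi(\lambda)
\end{equation}
for all $n$ and all $x \in \PP(V)$. Moreover, $\chi$ is continuous.
\end{lemma}

\begin{proof}
Let $P_\lambda F(x) = \sum_a \mu(a) F(\rho_\lambda(a)x)$ be the Markov operator. Fix $\lambda_0$ and a small $s$, and take $n_0$ from (R2) at $\lambda_0$. By \eqref{lipschitz}, the supremum in (R2) at $\lambda$ exceeds its value at $\lambda_0$ by at most
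\[
\sum_w \mu^{n_0}(w) \left( N\big(\rho_\lambda(w) \rho_{\lambda_0}(w)^{-1}\big)^{4s} - 1 \right) N(\rho_{\lambda_0}(w))^{4s}.
\]
This tends to zero as $\lambda \to \lambda_0$, by \eqref{moment} and dominated convergence. So for $\lambda$ near $\lambda_0$, the operator $P_\lambda^{n_0}$ contracts the $s$-H\"older seminorm by a fixed factor less than one. By \eqref{moment} and \eqref{lipschitz}, the operators $P_\lambda$ are uniformly bounded for this seminorm, and so are the functions $\phi_\lambda(x) = \sum_a \mu(a) \sigma(a,x)$.

By (R1), each function $P_\lambda^n(\phi_\lambda - \chi(\lambda))$ has mean zero for the stationary measure, so it is bounded by its seminorm. The series
\[
\psi_\lambda = \sum_{n \geq 0} P_\lambda^n(\phi_\lambda - \chi(\lambda))
\]
therefore converges uniformly, with a uniform bound near $\lambda_0$. It satisfies $\phi_\lambda + P_\lambda \psi_\lambda - \psi_\lambda = \chi(\lambda)$. This is \eqref{centered} for $n = 1$, and the cocycle identity gives the general case. Finally, \eqref{centered} shows that for fixed $x$ the continuous functions $\frac{1}{n} \sum_w \mu^n(w) \sigma(w,x)$ of $\lambda$ converge locally uniformly to $\chi$.
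\end{proof}

\begin{proof}[Proof of Theorem \ref{words}]
The coefficients of $S$ are measures. Hence, if Borel functions $u_n$ are locally uniformly bounded and converge pointwise to $u$, then $dd^c(u_n S) \to dd^c(uS)$. We use this three times.

Suppose that $dd^c \chi \wedge S = 0$, and let $g$ be a word of length $n$. For $0 < p < \mu^n(g)$, the measure
\[
\mu_p = (1+p)\mu^n - p\,\delta_g
\]
is a probability measure which charges every word of length $n$. The semigroup generated by these words contains a proximal element. It is strongly irreducible, because its Zariski closure has finite index in that of $\rho_\lambda(\Gamma)$. Let $\chi_p(\lambda)$ be the top exponent of $\mu_p$, which is locally bounded and psh, and let $\nu_{p,\lambda}$ be its stationary measure. By stationarity we may replace $\sigma$ with $\tilde\sigma_\lambda$ in the formula of (R1) for $\mu_p$. Then \eqref{centered} gives the identity
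\begin{equation}\label{variation}
\chi_p = (1+p)\, n \chi - p\, \varphi_{g,p}, \qquad \varphi_{g,p}(\lambda) = \int \tilde\sigma_\lambda(g,x) \, d\nu_{p,\lambda}(x).
\end{equation}
It follows that
\[
dd^c(\varphi_{g,p} S) = -\frac{1}{p} \, dd^c \chi_p \wedge S \leq 0.
\]

As $p \to 0$, every weak limit of $\nu_{p,\lambda}$ is stationary for $\mu^n$. By uniqueness it is the stationary measure $\nu_\lambda$ of $\mu$. So $\varphi_{g,p}$ converges pointwise to $\varphi_g(\lambda) = \int \tilde\sigma_\lambda(g,x) \, d\nu_\lambda(x)$, with a locally uniform bound by Lemma \ref{center}. We conclude that $dd^c(\varphi_g S) \leq 0$ for every word $g$.

Now apply this to the powers $g^q$. We have $\frac{1}{q}\sigma(g^q, x) \to \ell_g(\lambda)$ unless $x$ lies in the sum of the generalized eigenspaces of $g$ of non-maximal modulus. That subspace has no $\nu_\lambda$-mass, and $|\frac{1}{q}\sigma(g^q,x)| \leq \log N(g)$. Hence $\frac{1}{q}\varphi_{g^q} \to \ell_g$ pointwise, with a locally uniform bound, and $dd^c \ell_g \wedge S \leq 0$. This current is also positive, since $\ell_g$ is psh, so it vanishes.

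For the converse, note that $0 \leq \ell_w \leq \log\|w\|$, and that $\log\|w\|$ is at most the sum of the logarithms of the norms of the letters of $w$. By (R3) and uniform integrability, the averages $\frac{1}{n} \sum_w \mu^n(w) \ell_w$ converge pointwise to $\chi$, with a locally uniform bound. So (2) implies (1).
\end{proof}

\subsection{Tangency hypersurfaces}

\begin{proposition}\label{slice}
Let $U$ be a connected open set on which a word $b$ is proximal, and let $t_y$, $y \in \Gamma$, be the associated tangency functions. Let $S$ be a product, possibly empty, of currents $dd^c u_j$ with $u_j$ continuous and psh on $U$. Then $dd^c \chi \wedge S = 0$ on $U$ if and only if $S \wedge [t_y = 0] = 0$ on $U$ for every $y$ with $t_y \not\equiv 0$.
\end{proposition}

\begin{proof}
Write the spectral projector of $b$ as $\Pi = v \otimes f$, so that $t_y = f(yv)$. Let $e$ be the top eigenvalue of $b$. It is holomorphic, so $\ell_b = \log|e|$ is pluriharmonic. The matrices $e^{-n} b^n y$ converge locally uniformly to $\Pi y$, whose spectral radius is $|t_y|$. By (C4), if $t_y \not\equiv 0$ then
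\[
\ell_{b^n y} - n \ell_b \longrightarrow \log|t_y| \quad \text{in } L^1_{loc}(U).
\]
If $dd^c \chi \wedge S = 0$, then $S \wedge dd^c \ell_{b^n y} = 0$ by Theorem \ref{words} and (C1). So $S \wedge [t_y = 0] = 0$ by (C2).

Conversely, let $y_n$ be the random walk. By (R3) and Fubini's theorem, almost surely $\frac{1}{n}\log|t_{y_n}|$ tends to $\chi$ almost everywhere on $U$. By \eqref{moment} and the law of large numbers, these functions are almost surely locally uniformly bounded above. So $\frac{1}{n}[t_{y_n} = 0] \to dd^c \chi$ by (C4), and (C2) finishes the proof.
\end{proof}

\section{Double tangencies}\label{step2}

We return to families with values in $G$. In this section the index $i$ is fixed, and all matrices and spectral radii are taken in $V_i$.

\begin{proposition}\label{double}
Let the family be admissible and effective, with $\dim \Lambda \geq 2$. Suppose that an $i$-tangency function $t_y$ vanishes at $\lambda_0$, but not identically near $\lambda_0$. Then every neighborhood of $\lambda_0$ contains a point at which two $i$-tangency functions vanish with linearly independent differentials.
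\end{proposition}

It is enough to prove this after restricting to a two-dimensional submanifold through $\lambda_0$ on which $t_y \not\equiv 0$. We therefore assume that $\Lambda$ is an arbitrarily small ball around $\lambda_0$ in $\C^2$. On this ball the word $b$ which defines $t_y$ is proximal, with projector $\Pi = v \otimes f$ for holomorphic $v$ and $f$.

\subsection{A word which crosses one wall}

\begin{lemma}\label{wall}
There are a word $g$, a number $0 < \theta < 1$, and holomorphic coordinates $(\tau, u)$ centered at a point of $\Lambda$, such that uniformly near that point
\begin{equation}\label{twoterms}
e^{-n} g^n = v_1 \otimes f_1 + \zeta^n \exp(nu) \, v_2 \otimes f_2 + O(\theta^n).
\end{equation}
Here $e$ is a nowhere zero holomorphic function. The vectors $v_1, v_2$ and covectors $f_1, f_2$ are holomorphic, with $f_j(v_k) = \delta_{jk}$. The constant $\zeta$ has modulus one and is not a root of unity.
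\end{lemma}

\begin{proof}
A holomorphic map to $G$ with regular semisimple values is locally holomorphically conjugate to a map $h$ into the maximal torus. Let $\Omega \subset J_1$ be the set of jets with regular semisimple value such that $d\beta(h) \neq 0$ for all roots $\beta$, and $d\beta(h) \wedge d\beta'(h) \neq 0$ for all roots $\beta' \neq \pm\beta$. This is a Zariski open set. It is nonempty, since it contains a general jet with values in the torus.

By Lemma \ref{jets}, the jets at $\lambda_0$ of the words $x$ with $t_x(\lambda_0) \neq 0$ are Zariski dense in $J_1$. The open sets $\Omega x^{-1}$ therefore cover $J_1$, and a finite set $F$ of such words suffices. For $x \in F$ the matrix $\Pi y \Pi x$ has spectral radius $|t_y t_x|$. As in Proposition \ref{slice},
\[
\ell_{b^n y b^n x} - 2n\ell_b \longrightarrow \log|t_y t_x| \quad \text{in } L^1_{loc}(\Lambda).
\]
The limit is not pluriharmonic. Fix $n$ so large that none of the functions $\ell_{b^n y b^n x}$, $x \in F$, is pluriharmonic on $\Lambda$. Then choose $x \in F$ such that the jet of $g = b^n y b^n x$ at $\lambda_0$ lies in $\Omega$.

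The jet of $g$ lies in $\Omega$ at all points outside a proper analytic subset of $\Lambda$. By (C1) there is a small ball $B$ outside this subset on which $\ell_g$ is not pluriharmonic. On $B$ we conjugate $g$ to a map $h$ into the torus. Then $\ell_g$ is the maximum of the pluriharmonic functions $\log|\omega(h)|$, where $\omega$ runs over the weights of $V_i$.

Let $D \subset B$ be the set where $|\beta(h)| = |\beta'(h)| = 1$ for some roots $\beta' \neq \pm\beta$. It is a finite union of closed real submanifolds of codimension two, so $B \setminus D$ is connected and dense. On some open set, $\ell_g$ agrees with one of the functions $\log|\omega(h)|$. If $\ell_g$ were pluriharmonic on $B \setminus D$, the two would agree on $B \setminus D$, and so on $B$. Hence there is a point $\lambda_1 \in B \setminus D$ in the support of $dd^c \ell_g$.

After conjugating $h$ by the Weyl group, we have $|\alpha_j(h)| \geq 1$ at $\lambda_1$ for every $j$. If $|\alpha_i(h)| > 1$ there, then $g$ is proximal by \eqref{weights}, and $\ell_g$ is pluriharmonic near $\lambda_1$. So $|\alpha_i(h)| = 1$ at $\lambda_1$. Since $\lambda_1 \notin D$, we have $|\alpha_j(h)| > 1$ for $j \neq i$. Put $e = \omega_i(h)$. By \eqref{weights}, near $\lambda_1$ the eigenvalues of $e^{-1}g$ are $1$, $\alpha_i(h)^{-1}$, and numbers of modulus at most some $\theta < 1$.

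The function $\alpha_i(h)^{-1}$ is a submersion. So at some point close to $\lambda_1$ it takes a value $\zeta$ of modulus one which is not a root of unity. We center the coordinates at that point, with $\alpha_i(h)^{-1} = \zeta \exp(u)$.
\end{proof}

\subsection{Two hypersurfaces which cross}

We keep the notation of Lemma \ref{wall}. By Zariski density we can fix a word $x$ with $f(xv_1) f(xv_2) \neq 0$ at the origin. For any word $w$, \eqref{twoterms} gives
\begin{equation}\label{expansion}
e^{-n} \, t_{x g^n w} = A_w + \zeta^n \exp(nu) B_w + O(\theta^n),
\end{equation}
where $A_w = f(xv_1) f_1(wv)$ and $B_w = f(xv_2) f_2(wv)$. When $A_w B_w \neq 0$ at the origin, we choose a branch of
\[
z_w(\tau) = \log\left( -\frac{A_w(\tau,0)}{B_w(\tau,0)} \right)
\]
near $\tau = 0$.

\begin{lemma}\label{slopes}
There are two such words $w_1, w_2$, with functions $z_1, z_2$, and a small $\tau_0$ such that:
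\begin{enumerate}
\item the numbers $a_j = \re z_j(\tau_0)$ are nonzero and have the same sign;
\item $z_1'(\tau_0)/a_1 \neq z_2'(\tau_0)/a_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $(z_w'(0), z_w''(0))$ is a rational function of the $2$-jet of $w$ along the disc $u = 0$. We claim that this rational map to $\C^2$ is surjective. The orbit $Gv$ spans $V_i$, and $f_1, f_2$ are independent. So at the origin, $\gamma \mapsto f_1(\gamma v)/f_2(\gamma v)$ is a non-constant rational function on $G$. Take a point $\gamma$ at which it is finite, nonzero and submersive. For a curve through $\gamma$, we can choose the first derivative to give any value of $z'(0)$, and then the second derivative to give any value of $z''(0)$. This proves the claim.

By Lemma \ref{jets}, applied to the disc, there are three words whose vectors $(z_j'(0), z_j''(0))$ are pairwise linearly independent. The harmonic functions $h_j = \re z_j$ are then nonzero and pairwise non-proportional. We have
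\[
z_j' h_k - z_k' h_j = 2 h_k^2 \, \frac{\partial}{\partial \tau}\left( \frac{h_j}{h_k} \right).
\]
For $j \neq k$ this real-analytic function is not identically zero, because $h_j/h_k$ is real and non-constant. Choose $\tau_0$ outside the zero sets of these functions and of the $h_j$. Two of the three numbers $h_j(\tau_0)$ have the same sign.
\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
Take $w_1, w_2, \tau_0$ from Lemma \ref{slopes}, and let $\epsilon = \pm 1$ be the common sign of $a_1$ and $a_2$. As $M \to \infty$, any $\lfloor \sqrt{M} \rfloor$ consecutive powers of $\zeta$ become dense in the unit circle, uniformly in the starting point. So there are positive integers $n_j = n_j(M)$ with
\[
\frac{n_j}{M} \longrightarrow |a_j|, \qquad \zeta^{n_j} \longrightarrow \exp\big(\sqrt{-1}\, \im z_j(\tau_0)\big), \qquad j = 1, 2.
\]
Make the change of variables $u = \epsilon(1 + \xi)/M$. Then $\zeta^{n_j}\exp(n_j u)$ tends to $\exp(z_j(\tau_0) + a_j \xi)$. By \eqref{expansion}, the function $e^{-n_j} t_{x g^{n_j} w_j}$ converges, uniformly near $(\tau, \xi) = (\tau_0, 0)$, to
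\[
F_j(\tau, \xi) = B_{w_j}(\tau, 0) \Big( \exp\big(z_j(\tau_0) + a_j \xi\big) - \exp z_j(\tau) \Big).
\]
Both $F_1$ and $F_2$ vanish at $(\tau_0, 0)$. The differential of $F_j$ there is a nonzero multiple of $a_j \, d\xi - z_j'(\tau_0) \, d\tau$, and these two forms are independent by Lemma \ref{slopes}. A nondegenerate zero of a holomorphic map survives a uniformly small holomorphic perturbation. So for large $M$ the two tangency functions $t_{x g^{n_j} w_j}$ have a common zero in $\Lambda$ at which their differentials are independent.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{tangency}}\label{laststep}

\begin{proof}[Proof of Theorem \ref{tangency}]
The results of Section \ref{step1} apply to each $V_i$, and the potentials $\chi_{V_i}$ are continuous. We use induction on $k$, for all admissible families at once. For $k = 0$ both sets are $\Lambda$. For $k \geq 1$ put $S = T_{i_2} \wedge \ldots \wedge T_{i_k}$.

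Let $\lambda$ be a tangency of type $(i_1, \ldots, i_k)$. Let $t$ be the $i_1$-tangency function which vanishes on the first member $Z_1$ of its flag. By the induction hypothesis for the family over $Z_1$, the point $\lambda$ lies in the support of $S|_{Z_1}$. By (C2) it lies in the support of $S \wedge [t = 0]$. By Proposition \ref{slice} it lies in the support of $T_{i_1} \wedge S$.

Conversely, let $\lambda$ be in the support of $T_{i_1} \wedge S$, and let $U$ be a small connected neighborhood on which some word is proximal in $V_{i_1}$. By Proposition \ref{slice} and (C2), there is an $i_1$-tangency function $t \not\equiv 0$ such that $S$ is nonzero on a component $Z_1$ of the regular part of $\{t = 0\} \subset U$. By induction, the family over $Z_1$ has a tangency of type $(i_2, \ldots, i_k)$. This point is a tangency of type $(i_1, \ldots, i_k)$ in $U$.
\end{proof}

\begin{proposition}\label{effective}
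Part (2) of Theorem \ref{main} holds for admissible, effective families.
\end{proposition}

\begin{proof}
Here $r = \dim \Lambda$. Let $R = T_{i_1} \wedge \ldots \wedge T_{i_m}$ with $m + 2 \leq r$. It suffices to show that $R \wedge T_i$ and $R \wedge T_i^2$ have the same support. The second support is contained in the first. For the other inclusion, by Theorem \ref{tangency} we only need to consider a tangency $\lambda$ of type $(i_1, \ldots, i_m, i)$.

Represent its flag by connected submanifolds. The family over $Z_m$ is admissible and effective, and $\dim Z_m \geq 2$. An $i$-tangency function vanishes at $\lambda$, but not identically on $Z_m$. By Proposition \ref{double}, there are points of $Z_m$ arbitrarily close to $\lambda$ at which two $i$-tangency functions vanish with independent differentials on $Z_m$. At such a point their zero sets extend $Z_0 \supset \ldots \supset Z_m$ to a flag of type $(i_1, \ldots, i_m, i, i)$. By Theorem \ref{tangency}, $\lambda$ is in the support of $R \wedge T_i^2$.
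\end{proof}

It remains to remove the two additional hypotheses.

\begin{lemma}\label{reduction}
Under the hypothesis of Theorem \ref{main}, there are a proper analytic subset $Y \subset \Lambda$ and words $w_1, \ldots, w_r$ such that the following hold at every $\lambda \notin Y$:
\begin{enumerate}
\item $\rho_\lambda(\Gamma)$ is Zariski dense;
\item near $\lambda$, the family is conjugate to the pullback, by a holomorphic submersion, of an effective family of dimension $r$;
\item the functions $\tr \Ad \rho(w_j)$ have independent differentials at $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (Z1), the first condition holds outside a proper analytic subset. Consider the map
\[
\Phi: G \times \Lambda \to G^{\A}, \qquad \Phi(\gamma, \lambda) = (\gamma \rho_\lambda(a) \gamma^{-1})_{a \in \A}.
\]
Its rank does not depend on $\gamma$. At a Zariski dense parameter, the rank is $\dim G$ plus the codimension of the space of trivial vectors. So after removing a further proper analytic subset, $\Phi$ has constant rank $\dim G + r$. Near a given point $(1, \lambda)$, finitely many components of $\Phi$ already have this rank, and the others are constant on their local fibers.

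Let $\Lambda'$ be a small $r$-dimensional submanifold through $\lambda$ which is transverse to the trivial vectors. Then $\Phi$ is an immersion on $G \times \Lambda'$, so the family over $\Lambda'$ is effective. By the constant rank theorem, each fiber of $\Phi$ near $(1, \lambda)$ meets $G \times \Lambda'$ in one nearby point. This gives a holomorphic map $\gamma$ to $G$ and a holomorphic retraction $\pi$ onto $\Lambda'$ with $\rho = \gamma \, (\rho \circ \pi) \, \gamma^{-1}$ near $\lambda$. This proves (2).

The function $\tr \Ad$ is not constant on $G$. By Lemma \ref{jets}, the differentials of the functions $\tr \Ad \rho(w)$ span the cotangent space of $\Lambda'$ at $\lambda$. We choose $r$ of them which are independent, and add to $Y$ the set where they are dependent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction}, outside $Y$ every product of the $T_i$ is locally the pullback of the corresponding product on a manifold of dimension $r$. A product of more than $r$ factors therefore vanishes outside $Y$. By (C1) it vanishes everywhere, which proves (1).

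For (2), put $R = \bigwedge_{i \in I} T_i$ and $R' = \bigwedge_{i \in I} T_i^{k_i}$. We have $\supp R' \subset \supp R$. If $|I| = r$ then $R' = R$, so assume $|I| < r$. Let $E$ be the union of $Y$ with the set where all of the functions $\tr \Ad \rho(w_j)$ are real. It is closed, and by Lemma \ref{real} the family is admissible outside $E$. By Proposition \ref{effective} and part (2) of Lemma \ref{reduction}, the currents $R$ and $R'$ have the same support in $\Lambda \setminus E$.

Suppose that $R' = 0$ on an open set $U$. Then $R$ is supported in $E$ on $U$. By part (3) of Lemma \ref{reduction}, $E \setminus Y$ is a real submanifold whose complex tangent spaces have dimension $\dim \Lambda - r$. This is less than $\dim \Lambda - |I|$, so $R = 0$ on $U \setminus Y$ by (C3). By (C1), $R = 0$ on $U$. Hence $\supp R \subset \supp R'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{powers}]
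By \eqref{linear}, $dd^c \chi_V = \sum m_i T_i$, so its support is the union of the sets $\Bif_{\{i\}}$ with $m_i > 0$. The support of $(dd^c \chi_V)^k$ is contained in this union. It contains each of these sets by Theorem \ref{main}, since $(dd^c \chi_V)^k \geq m_i^k T_i^k$.
\end{proof}

\section{Examples}\label{examples}

\subsection{$PSL_2$}

Consider a non-trivial, generically faithful holomorphic family of non-elementary representations of a finitely generated group in $PSL_2(\C)$. Take a measure with an exponential moment whose support generates the group as a semigroup, and use this support as the alphabet. A non-elementary subgroup is Zariski dense, so Corollary \ref{powers} applies to local lifts of the family. By Theorem 3.9 of \cite{DD1}, the support of $T$ is Sullivan's bifurcation locus. Hence $T^k$ is supported on the whole bifurcation locus for $1 \leq k \leq r$, as Deroin and Dujardin conjectured.

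\subsection{A point of every $\Bif_I$}

Let $G$ have rank $m$, and let $\Lambda = G^3$ carry the tautological family on three letters $b, c, y$. By (Z1) we can choose a pair $b, c$ which generates a Zariski dense subgroup, with $b$ loxodromic. After conjugation, $b$ lies in the torus and $|\alpha_j(b)| > 1$ for all $j$. Let $\iota_j: SL_2(\C) \to G$ be the homomorphism attached to $\alpha_j$, and put
\[
y(s) = \iota_1 \begin{pmatrix} s_1 & -1 \\ 1 & 0 \end{pmatrix} \cdots \, \iota_m \begin{pmatrix} s_m & -1 \\ 1 & 0 \end{pmatrix}.
\]
The factors with $j \neq i$ fix the highest weight vector of $V_i$, and they do not change the coefficient of $\alpha_i$ in a weight. So the $i$-tangency function of $b$ and $y$ takes the value $s_i$ at $(b, c, y(s))$. These $m$ functions vanish at $(b, c, y(0))$ with independent differentials, and the family is admissible near this point. By Theorem \ref{tangency}, the point lies in every $\Bif_I$. Here $r = 2 \dim G$, so by Theorem \ref{main} every product of at most $2 \dim G$ bifurcation currents is nonzero.

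\subsection{$SL_4$}

The sets $\Bif_{\{i\}}$ can be different. Take a finite tuple in $SL_4(\R)$ of matrices with positive entries which generates a Zariski dense semigroup. Let it include a loxodromic matrix, and a circulant matrix $a$ with eigenvalues $4, \pm\sqrt{-1}, 1/4$. Let $\Lambda$ be a small neighborhood of this tuple in the space of complex tuples. The logarithm of the spectral radius of $a$ on $\bigwedge^2 \C^4$ is not pluriharmonic near the tuple, so the tuple lies in $\Bif_{\{2\}}$ by Theorem \ref{words}.

On the other hand, a positive matrix sends the nonzero vectors of Rugh's complex cone $\{z : \re(z_j \bar z_k) \geq 0 \text{ for all } j, k\}$ into the interior of this cone, see \cite{Ru}. The same is then true for all of the letters throughout $\Lambda$. On the cone, the linear form $L(z) = \sum z_j$ is comparable in modulus to the norm. For a nonzero $z$ in the cone, $\chi_{V_1}$ is therefore the locally uniform limit of the pluriharmonic functions $\frac{1}{n}\sum_w \mu^n(w) \log|L(wz)|$. So $\Bif_{\{1\}}$ is empty.

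\subsection{$SL_2 \times SL_2$}

Theorem \ref{main} fails for semisimple groups which are not simple. Take two effective one-parameter families in $SL_2(\C)$ on the same alphabet, the first of which has a nonzero bifurcation current. Their product is a generically Zariski dense family in $SL_2(\C) \times SL_2(\C)$ with two moduli. The first exponent depends on one variable only, so $T_1 \neq 0$ and $T_1^2 = 0$.

\begin{thebibliography}{BGGT}

\bibitem[AB]{AB} M. Astorg and F. Bianchi, \emph{Higher bifurcations for polynomial skew products}, J. Mod. Dyn. 18 (2022).

\bibitem[BB]{BB} G. Bassanelli and F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\mathbb{P}^k$}, J. Reine Angew. Math. 608 (2007).

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem[BQ]{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

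\bibitem[BKW]{BKW} S. Beraha, J. Kahane and N. J. Weiss, \emph{Limits of zeroes of recursively defined polynomials}, Proc. Nat. Acad. Sci. U.S.A. 72 (1975).

\bibitem[BL]{BL} P. Bougerol and J. Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

\bibitem[BGGT]{BGGT} E. Breuillard, B. Green, R. Guralnick and T. Tao, \emph{Strongly dense free subgroups of semisimple algebraic groups}, Israel J. Math. 192 (2012).

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem[DM]{DM} L. DeMarco, \emph{Dynamics of rational maps: a current on the bifurcation locus}, Math. Res. Lett. 8 (2001).

\bibitem[DD1]{DD1} B. Deroin and R. Dujardin, \emph{Random walks, Kleinian groups, and bifurcation currents}, Invent. Math. 190 (2012); arXiv:1011.1365.

\bibitem[DD2]{DD2} B. Deroin and R. Dujardin, \emph{Complex projective structures: Lyapunov exponent, degree, and harmonic dimension}, Duke Math. J. 166 (2017); arXiv:1308.0541.

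\bibitem[Du]{Du} R. Dujardin, \emph{The supports of higher bifurcation currents}, Ann. Fac. Sci. Toulouse Math. 22 (2013); arXiv:1202.3249.

\bibitem[MB]{MB} F. Martin-Baillon, \emph{Lyapunov exponents and stability properties of higher rank representations}, arXiv preprint.

\bibitem[P]{P} Y. Peres, \emph{Analytic dependence of Lyapunov exponents on transition probabilities}, in Lyapunov exponents (Oberwolfach, 1990), Lecture Notes in Math. 1486, Springer, 1991.

\bibitem[Ru]{Ru} H. H. Rugh, \emph{Cones and gauges in complex spaces: spectral gaps and complex Perron-Frobenius theory}, Ann. of Math. 171 (2010).

\bibitem[T]{T} J. Tits, \emph{Free subgroups in linear groups}, J. Algebra 20 (1972).

\end{thebibliography}

\end{document}
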